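\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{The geometrically finite-dimensional Grothendieck conjecture\\
for affine hyperbolic curves over finitely generated fields\\ of characteristic zero}
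\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an affine hyperbolic curve over a finitely generated field of characteristic zero is determined by the outer Galois action on a finite-dimensional quotient of its geometric fundamental group. The quotient is an $\ell$-adic Lie group with an open $2$-step nilpotent subgroup. It depends only on $\ell$ and the type $(g,r)$, not on the curve or the field. It is metabelian when $g\geq1$ and $r\geq3$, and $3$-step solvable in every case. We begin with a Torelli theorem for the Robin constants of unitary characters. We then recover finitely many of these constants from the Galois action, as archimedean heights of $1$-motives. An o-minimal compactness argument shows that a bounded number of them suffices.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

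The following conventions hold throughout the introduction. Let $\ell$ be a prime and $k$ a field finitely generated over $\Q$. Let $U_1,U_2$ be smooth curves over $k$ of type $(g,r)$, that is, of genus $g$ with $r$ geometric cusps. We assume $r\geq1$ and $2g-2+r>0$. Let $\Delta_i$ be the maximal pro-$\ell$ quotient of the geometric fundamental group of $U_i$, and $H_i$ its abelianization. An isomorphism between characteristic quotients of $\Delta_1$ and $\Delta_2$ is \emph{equivariant} if it is compatible with the outer actions of $G_k$. An isomorphism over $G_k$ between the corresponding quotients of the arithmetic fundamental groups always restricts to an equivariant one.

By the work of Nakamura \cite{Na}, Tamagawa \cite{Ta} and Mochizuki \cite{Mo}, a hyperbolic curve over $k$ is determined by its arithmetic fundamental group. One would like to know how little of this group is needed. Size has mainly been measured by derived length, with the following results.

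\begin{theorem}[cf.\ \cite{Mo} Theorem 18.1]
A hyperbolic curve over a sub-$\ell$-adic field is determined by its geometrically pro-$\ell$, $5$-step solvable fundamental group.
\end{theorem}

\begin{theorem}[cf.\ \cite{Y1} Theorem 4.12]
An affine hyperbolic curve over $k$ is determined by its geometrically $5$-step solvable profinite fundamental group. Four steps suffice if $r\geq3$ and $(g,r)\neq(0,3),(0,4)$.
\end{theorem}

\begin{theorem}[cf.\ \cite{Y2} Theorems A and B, Proposition 4.2, Remark 4.3]\label{known}
A hyperbolic curve over $k$ of type $\neq(1,1)$ is determined by its geometrically metabelian profinite fundamental group. In genus zero the pro-$\ell$ metabelian quotient suffices. In type $(1,1)$ three steps suffice and two do not (see also \cite{CD}).
\end{theorem}

Theorem \ref{known} settles the question of derived length. However, all these quotients are infinite-dimensional. Even the pro-$\ell$ metabelian quotient contains a module of positive rank over an Iwasawa algebra, and it records the cohomology of infinitely many coverings. By contrast, Faltings' isogeny theorem for abelian varieties uses one representation, whose dimension is known in advance. This suggests a different question.

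\begin{question}\label{question}
Is there a quotient of the geometric fundamental group which is an $\ell$-adic Lie group, depends only on $(g,r)$ and $\ell$, and determines the curve over every $k$?
\end{question}

We answer this affirmatively for all affine hyperbolic curves. For a pro-$\ell$ group $G$, put $G_{(n)}:=\Ker(G\to G^{\rm ab}/\ell^n)$ and $C^3(G):=[[G,G],G]$, and let $G''$ be the second derived subgroup. For a curve $U$ of type $(g,r)$ with geometric pro-$\ell$ fundamental group $\Delta$, define
\[
Q_n(U):=\Delta\big/\bigl((\Delta^\flat)''\cdot C^3(\Delta^\flat_{(n)})\bigr),\qquad
\Delta^\flat:=\begin{cases}\Delta&(g\geq1\text{ and }r\geq3)\\ \Delta_{(2)}&(\text{otherwise}).\end{cases}
\]
The image of $\Delta^\flat_{(n)}$ is open, finitely generated and nilpotent of class at most $2$. Hence $Q_n(U)$ is a compact $\ell$-adic Lie group. It is metabelian in the first case and $3$-step solvable in the second.

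\begin{theorem}[Theorems \ref{mainA} and \ref{mainB}]\label{main}
Let $b\geq2$. There is an integer $n_0=n_0(g,r,\ell,b)$ with the following property. For all $k$, $U_1$, $U_2$ as above, all $n\geq n_0$ and every equivariant isomorphism
\[
\alpha:Q_n(U_1)\xrightarrow{\sim}Q_n(U_2),
\]
there is a unique $k$-isomorphism $U_1\xrightarrow{\sim}U_2$ which induces the same map $H_1/\ell^b\to H_2/\ell^b$ as $\alpha$.
\end{theorem}

The essential point is that $n_0$ is independent of the curves and of the field. The theorem has the following consequences.

\begin{corollary}[Corollary \ref{cor}(1)]
There is a compact $\ell$-adic Lie group $\mathcal L=\Out(Q_{n_0})$, depending only on $(g,r)$ and $\ell$, such that over every $k$ a curve of type $(g,r)$ is determined by the conjugacy class of its monodromy representation $G_k\to\mathcal L$.
\end{corollary}

\begin{corollary}[Corollary \ref{cor}(2)]
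Let $m=2$ if $g\geq1$ and $r\geq3$, and $m=3$ otherwise. For every equivariant isomorphism between the maximal $m$-step solvable quotients of $\Delta_1$ and $\Delta_2$, a unique $k$-isomorphism $U_1\xrightarrow{\sim}U_2$ induces the same map $H_1\to H_2$.
\end{corollary}

\begin{remark}
(1) If $3g-3+r>0$, no finite quotient can replace $Q_n$, since the Galois action on a finite group becomes trivial over a finite extension. In type $(1,1)$ the derived length $3$ cannot be lowered, by Theorem \ref{known}. We do not know whether a finite-dimensional metabelian quotient suffices for the other types with $g=0$ or $r\leq2$.

(2) Our proof gives no explicit value of $n_0$. It needs cusps and an archimedean place, so it does not treat proper curves or positive characteristic.
\end{remark}

The proof has four steps. The first three concern the case $g\geq1$, $r\geq3$.

\medskip\noindent\underline{Outline of the proof of Theorem \ref{main}}
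\begin{description}
\item[Step 1 (section \ref{s1}).] To a cusp $x$ and a finite character $\psi$ unramified at $x$ we attach a real number $R_x(\psi)$, the constant term of a twisted Green function. These numbers determine the complex curve, even when the characters of two curves are matched only by an $\ell$-adic isomorphism. They blow up exactly at the trivial character, which forces that isomorphism to be integral. The shape of the singularity then gives the Jacobian and the cusps.
\item[Step 2 (section \ref{s2}).] For characters of order dividing $\ell^n$, we extract from $Q_n(U)$ the Tate module of a $1$-motive whose archimedean height is $R_x(\psi)-R_x(\psi')$. The Tate conjecture for $1$-motives shows that $\alpha$ preserves this real number, up to a common factor.
\item[Step 3 (section \ref{s3} and subsection \ref{s41}).] Suppose there are counterexamples for arbitrarily large $n$. Their moduli need not converge. But the Robin constants are definable analytic functions on moduli space. So there is a pair of complex curves satisfying every polynomial relation that holds for almost all $n$. Step 1 applied to this pair gives a contradiction.
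\item[Step 4 (subsection \ref{s42}).] The remaining types follow by descent from one abelian covering.\hfill$\Box$
\end{description}

Several ingredients come from earlier work. Nakamura \cite{Na} recovered the cross-ratios of a genus zero curve from their Kummer classes, and our heights are a substitute for cross-ratios in positive genus. The use of Fox calculus to describe the Galois action follows Ihara \cite{Ih}. The Tate conjecture for $1$-motives is due to Jannsen \cite{Ja}, and Topaz \cite{To} used $1$-motives in birational anabelian geometry. The Hodge-theoretic precedent for a finite-dimensional statement is the pointed Torelli theorem of Hain and Pulte \cite{Ha,Pu}, where the integral lattice is part of the data. The Noetherian property behind Step 3 is familiar in tame geometry (cf.\ \cite{Tou}).

\addcontentsline{toc}{section}{Notation}
\section*{Notation}

\begin{enumerate}[(a)]
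\item We keep the symbols $G_{(n)}$, $C^3(G)$, $\Delta^\flat$ and $Q_n(U)$. Subgroups of profinite groups are closed, and $\Int(h)$ is conjugation by $h$.
\item We fix an embedding of abstract fields $\Q_\ell\subset\C$. When $k\subset\C$, we take $\overline k$ inside $\C$ and use $(e^{2\pi i/\ell^m})_m$ as the basis of $\Z_\ell(1)$. We then identify $\Delta$ with the pro-$\ell$ completion of $\pi_1(U(\C))$.
\item Let $U=X-S$ be a compact Riemann surface of genus $g$ with $r$ points removed. Put $H_\Z:=H_1(U,\Z)$ and $H:=H_\Z\otimes\Z_\ell$. For $y\in S$, let $\sigma_y$ be a positive loop around $y$, or its class in $H_\Z$. The only linear relation among these classes is $\sum_y\sigma_y=0$.
\item Assume $r\geq3$. Put $\T:=\Hom(H_\Z,S^1)$ and, for $x\in S$,
\[
\T_x:=\{\psi\in\T\mid\psi(\sigma_x)=1\},\qquad
\T_x^\circ:=\{\psi\in\T_x\mid\psi(\sigma_y)\neq1\text{ for all }y\neq x\}.
\]
Any two of the $\sigma_y$ are part of a basis of $H_\Z$. So $\T_x$ is a subtorus, and $\T_x^\circ$ is dense and open in it. The suffix $[\ell^n]$ or $[\ell^\infty]$ denotes the elements of order dividing $\ell^n$, or of $\ell$-power order. Such elements are characters of $H$.
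\item Given two curves, we add an index $1$ or $2$ to these symbols. For an isomorphism $\varphi:H_1\to H_2$, put $\varphi_*\psi:=\psi\circ\varphi^{-1}$.
\end{enumerate}

\section{The Robin constants of a punctured Riemann surface}\label{s1}

This section is analytic. Subsection \ref{s11} defines the Robin constants and estimates them. Subsection \ref{s12} shows that they determine the surface.

\medskip\noindent{\bf Notation of section \ref{s1}.} We assume $g\geq1$ and $r\geq3$. We fix a conformal metric on $X$ and coordinates $z_y$ at the points $y\in S$, such that the closed discs $D_y=\{|z_y|\leq1\}$ are disjoint. Implied constants depend only on these data.

\subsection{The behaviour near the trivial character}\label{s11}

\begin{definition}
Let $\psi\in\T_x$ be non-trivial of finite order. Let $X_\psi\to X$ be the cyclic covering with group $\Gamma=H_\Z/\Ker\psi$. It is \'etale over $x$, and we choose a point $\tilde x$ above $x$. A function $F$ on $X_\psi$ is \emph{$\psi$-equivariant} if $F\circ\gamma=\psi(\gamma)F$ for all $\gamma\in\Gamma$. The divisor $\sum_\gamma\psi(\gamma)\,\gamma\tilde x$ has degree zero. Hence there is a unique $\psi$-equivariant function $\mathcal G_\psi$ which is harmonic outside the fibre of $x$ and satisfies
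\[
\mathcal G_\psi=-\log|z_x|+R_x(\psi)+o(1)\quad\text{at }\tilde x
\]
for some constant $R_x(\psi)$. We call it the \emph{Robin constant}. The difference
\[
R_x(\psi,\psi'):=R_x(\psi)-R_x(\psi')
\]
does not depend on the coordinate $z_x$.
\end{definition}

For a $\psi$-equivariant $F$ of finite energy, put $\mathcal E(F):=|\Gamma|^{-1}\int_{X_\psi}|dF|^2$. Let $\lambda(F)$ be the mean of $F$ on the circle $|z_x|=1$ around $\tilde x$.

\begin{lemma}\label{var}
\begin{enumerate}[(1)]
\item We have $R_x(\psi)=R_x(\overline\psi)>0$ and $2\pi/R_x(\psi)=\min_F\mathcal E(F)/|\lambda(F)|^2$.
\item $R_x$ is bounded outside every neighbourhood of $1$ in $\T_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Add $\psi(\gamma)\log|z_x|$ to $\mathcal G_\psi$ on the unit disc around each $\gamma\tilde x$. The result $F_0$ is Lipschitz and $\psi$-equivariant, and $\lambda(F_0)=R_x(\psi)$. Green's formula gives $|\Gamma|^{-1}\int\langle dF,dF_0\rangle=2\pi\lambda(F)$. So $\mathcal E(F_0)=2\pi R_x(\psi)>0$, and the Cauchy--Schwarz inequality gives the formula. Complex conjugation gives the symmetry.

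(2) Suppose $R_x(\psi_j)\to\infty$. Choose $F_j$ with $\lambda(F_j)=1$ and $\mathcal E(F_j)\to0$. Pull them back to the universal covering of $U\cup\{x\}$. By the Poincar\'e inequality, $F_j\to1$ in $L^2$ on compact sets. Equivariance then gives $\psi_j(\gamma)\to1$ for every $\gamma\in H_\Z$.
\end{proof}

For real numbers $a=(a_y)_{y\in S}$ with sum zero, let $h_a$ be a harmonic function on $U$ such that $h_a-a_y\log|z_y|$ is harmonic at each $y$. Every class $\eta\in H^1(U,\R)$ is represented by a unique form
\begin{equation}\label{split}
\eta=\omega+*dh_a,\qquad \omega\text{ harmonic on }X,\quad a_y=\eta(\sigma_y)/2\pi .
\end{equation}
With $\|\cdot\|$ the $L^2$-norm on $X$, put
\[
\nu(\eta):=\|\omega\|^2+2\pi\sum_y|a_y|.
\]

\begin{lemma}\label{asym}
Let $\eta\to0$ through non-zero classes such that $\eta(\sigma_x)=0$ and $e^{i\eta}$ has finite order. Then
\[
R_x(e^{i\eta})=2\pi/\nu(\eta)+O(1).
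\]
\end{lemma}

\begin{proof}
Write $\nu=\nu(\eta)$. We must show that the minimum in Lemma \ref{var}(1) is $\nu+O(\nu^2)$.

An equivariant function has the form $F=u\exp(i\int_x\eta)$ with $u$ a function on $U$, and $|dF|=|du+iu\eta|$. On $D_y$ write $\eta=a_y\,d\arg z_y+d\theta_y$, where $\theta_y$ is harmonic and $\theta_y(y)=0$. Let $c_{y,m}(u)$ be the Fourier coefficients of $e^{i\theta_y}u$ on $\partial D_y$. Then $\lambda(F)=c_{x,0}(u)$.

Let $\tilde\eta$ be equal to $\eta$ outside the discs and to $d\theta_y$ on $D_y$. For given boundary values, the least values of $\int_{D_y}|du+iu\eta|^2$ and $\int_{D_y}|du+iu\tilde\eta|^2$ are respectively
\[
2\pi\sum_m|m+a_y|\,|c_{y,m}|^2\qquad\text{and}\qquad 2\pi\sum_m|m|\,|c_{y,m}|^2 .
\]
For $m\neq0$ we have $|m+a_y|=|m|(1+O(\nu))$. So, up to a factor $1+O(\nu)$, our minimum is the infimum of $q(u)/|c_{x,0}(u)|^2$ over functions $u$ of finite energy on $X$, where
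\[
q(u):=\|du+iu\tilde\eta\|^2+2\pi\sum_y|a_y|\,|c_{y,0}(u)|^2 .
\]

We have $\tilde\eta=\omega+*d\tilde h$, where $\tilde h$ is the Lipschitz function obtained from $h_a$ by subtracting $a_y\log|z_y|$ on $D_y$. Hence $\tilde\eta$ is orthogonal to all exact forms, $\|\tilde\eta\|^2=\|\omega\|^2+O(\nu^2)$, and $\sup|\tilde\eta|=O(\nu^{1/2})$.

Write $u=c+v$, with $c$ constant and $v$ of mean zero, and put $\varepsilon:=\|dv\|$. The function $\theta_y$ has mean zero on $\partial D_y$. So the Poincar\'e and trace inequalities give $c_{y,0}(u)=c(1+O(\nu))+O(\varepsilon)$. Expanding, and using $\langle dv,\tilde\eta\rangle=0$, we obtain
\[
q(u)-\nu|c_{x,0}(u)|^2=\varepsilon^2+O\bigl(\nu^2|c|^2+\nu|c|\varepsilon+\nu^{1/2}\varepsilon^2\bigr).
\]
Taking $u=1$ gives the upper bound. For small $\nu$, the right-hand side is at least $\varepsilon^2/2-O(\nu^2|c|^2)$. Since $|c|^2=O(|c_{x,0}(u)|^2+\varepsilon^2)$, we get $q(u)\geq(\nu-O(\nu^2))|c_{x,0}(u)|^2$. This is the lower bound.
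\end{proof}

\subsection{The Torelli theorem for Robin constants}\label{s12}

\begin{proposition}\label{torelli}
Let $U_1,U_2$ be Riemann surfaces of type $(g,r)$, let $x\mapsto x'$ be a bijection $S_1\to S_2$, and let $\varphi:H_1\to H_2$ be an isomorphism of $\Z_\ell$-modules. Assume the following.
\begin{enumerate}[(i)]
\item There is $\mu\in\Z_\ell^\times$ such that $\varphi(\sigma_x)=\mu\sigma_{x'}$ for all $x$, and the induced map $H_1(X_1,\Z_\ell)\to H_1(X_2,\Z_\ell)$ multiplies the intersection form by $\mu$.
\item For each $x$ there is a real number $t_x\neq0$ such that
\[
R_{x'}(\varphi_*\psi,\varphi_*\psi')=t_xR_x(\psi,\psi')\qquad(\psi,\psi'\in\T_x^\circ[\ell^\infty]).
\]
\end{enumerate}
Then $t_x=1$ for all $x$. If moreover $\mu=1$, then $\varphi$ is induced by an isomorphism $U_1\to U_2$.
\end{proposition}

\begin{proof}
\emph{Integrality.} Let $\Xi\subset\T_x\times\T_{x'}$ be the closure of the graph of $\varphi_*$ on $\T_x[\ell^\infty]$. It is a closed subgroup that surjects onto both factors. The part of the graph lying over $\T_x^\circ$ is dense in $\Xi$, because $\T_x^\circ$ is dense and open and the projection is open.

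By Lemmas \ref{var}(2) and \ref{asym}, $R_x(\psi)$ tends to infinity exactly when $\psi\to1$, and likewise for $R_{x'}$. So (ii) shows that $\Xi$ has no point $(1,\chi)$ or $(\chi,1)$ with $\chi\neq1$. Thus $\Xi$ is the graph of an isomorphism of tori. This means that $\varphi$ induces an isomorphism $H_{1,\Z}/\Z\sigma_x\to H_{2,\Z}/\Z\sigma_{x'}$. Applying this to two different cusps gives $\varphi(H_{1,\Z})=H_{2,\Z}$. In particular $\mu=\pm1$.

\emph{The Hodge structure.} Now $\varphi_*$ is defined on real cohomology. In terms of \eqref{split},
\[
\varphi_*(\omega+*dh_a)=\varphi_*\omega+\rho(a)+*dh_{a'},\qquad a'_{y'}=\mu a_y,
\]
for a linear map $\rho$ with values in $H^1(X_2,\R)$. So $\nu(\eta)$ and $\nu(\varphi_*\eta)$ are comparable near $0$. By (ii) and Lemma \ref{asym},
\[
\nu(\eta)=t_x\,\nu(\varphi_*\eta)+O(\nu(\eta)^2)
\]
for a dense set of small $\eta$ with $\eta(\sigma_x)=0$. By continuity this holds for all such $\eta$. Take $\eta=s\omega+s^2*dh_a$ with $a_x=0$, put $|a|=\sum|a_y|$, and let $s\to0$. We find
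\[
s^2\bigl(\|\omega\|^2+2\pi|a|\bigr)=t_x\Bigl(s^2\bigl(\|\varphi_*\omega\|^2+2\pi|a|\bigr)+2s^3\langle\varphi_*\omega,\rho(a)\rangle\Bigr)+O(s^4).
\]
Hence $t_x=1$, $\|\varphi_*\omega\|=\|\omega\|$ and $\rho(a)=0$. Letting $x$ vary, and using $r\geq3$, we get $\rho=0$.

\emph{The curve.} Assume $\mu=1$. Then $\varphi_*$ preserves the intersection form and the Hodge norm on $H^1(X_1,\R)$, hence the Hodge star operator. So it defines an isomorphism of principally polarized Jacobians.

Suppose that the form \eqref{split} has periods in $2\pi\Z$. Then $\exp(h_a+i\int*dh_a)$ is a meromorphic section, with divisor $\sum a_yy$, of the flat line bundle with monodromy $e^{-i\omega}$. Since $\rho=0$, our isomorphism of Jacobians therefore sends $[y-z]$ to $[y'-z']$ for all $y,z\in S_1$.

By the classical Torelli theorem it equals $\pm f_*$ for an isomorphism $f:X_1\to X_2$. The sign can be taken to be $+$ if $g=1$ or $X_1$ is hyperelliptic. Thus
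\[
f(y)-f(z)\sim\pm(y'-z')\qquad(y,z\in S_1).
\]
We claim that $f(y)=y'$ for all $y$, with sign $+$. If $g=1$, this holds after composing $f$ with a translation. Let $g\geq2$.

If the sign is $-$, then $X_2$ is not hyperelliptic, so $f(y)+y'=f(z)+z'$ as divisors. This gives $f(y)=z'$ for every $z\neq y$, which is impossible as $r\geq3$. So the sign is $+$. If $f(y)\neq y'$, then for every $z\neq y$ the divisors $f(y)+z'$ and $y'+f(z)$ are distinct and linearly equivalent. So $z'$ is the hyperelliptic conjugate of $f(y)$, which is again impossible. This proves the claim.

Finally, $f$ and $\varphi$ agree on both summands of \eqref{split}. Hence $f$ induces $\varphi$.
\end{proof}

\section{The group-theoretical reconstruction of Robin constants}\label{s2}

Subsection \ref{s21} explains why the height of a $1$-motive depends only on its Tate module. Subsection \ref{s22} attaches Galois modules to $Q_n(U)$ and a character. In subsection \ref{s23} we use them to compare the Robin constants of two curves.

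\medskip\noindent{\bf Notation of section \ref{s2}.} We assume $g\geq1$ and $r\geq3$. The field $k\subset\C$ is finitely generated, and $\chi$ is its cyclotomic character. We fix $n\geq1$ and put $K_0:=\Q(e^{2\pi i/\ell^n})$. Since $\ell$ is totally ramified in $K_0$, the algebra $K:=K_0\otimes\Q_\ell$ is a subfield of $\C$.

\subsection{Heights of $1$-motives}\label{s21}

A $1$-motive \cite[\S10]{De1} is a complex $\mathbf M=[L\xrightarrow{u}\mathbf G]$, where $\mathbf G$ is an extension of an abelian variety $\mathbf A$ by a torus $\mathbf T$. We always assume that the lattice $L$ is constant and $\mathbf T$ is split. The rational Tate module $V(\mathbf M)$ has weights $0,-1,-2$, with $\Gr_0=L\otimes\Q_\ell$ and $W_{-2}=X_*(\mathbf T)\otimes\Q_\ell(1)$. We recall the proof of the following result of Jannsen \cite{Ja}.

\begin{lemma}\label{tate}
The map $\Hom(\mathbf M_1,\mathbf M_2)\otimes\Q_\ell\to\Hom_{G_k}(V(\mathbf M_1),V(\mathbf M_2))$ is bijective.
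\end{lemma}

\begin{proof}
On both sides a map respects the weight filtration and is determined by its graded pieces. For abelian varieties the statement is Faltings' theorem \cite{Fa}, and for lattices and tori it is clear. So we need only show that the graded pieces $\theta_L,\theta_{\mathbf A},\theta_{\mathbf T}$ of a Galois map $\theta$ come from the left-hand side.

The group $\mathbf A(k)$ is finitely generated (Mordell--Weil--Lang--N\'eron), and $k^\times$ is free modulo a finite group. Hence $\mathbf G(k)$ is free modulo a finite group, and the Kummer map $\mathbf G(k)\otimes\Q_\ell\to H^1(k,V(\mathbf G))$ is injective.

The obstruction to lifting a pair $(\theta_{\mathbf A},\theta_{\mathbf T})$ to a homomorphism $\mathbf G_1\to\mathbf G_2$ is linear in the pair, with values in $\Hom(X^*(\mathbf T_2),\mathbf A_1^\vee(k))$. After tensoring with $\Q_\ell$, its Kummer image is the obstruction to lifting on Tate modules, which vanishes. So $\theta|_{W_{-1}}$ comes from some $\theta_{\mathbf G}\in\Hom(\mathbf G_1,\mathbf G_2)\otimes\Q_\ell$. The same argument applies to the obstruction $\theta_{\mathbf G}u_1-u_2\theta_L\in\Hom(L_1,\mathbf G_2(k))\otimes\Q_\ell$.
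\end{proof}

There is a unique continuous homomorphism $\mathbf G(\C)\to X_*(\mathbf T)\otimes\R$ extending $\log|\cdot|$ on $\mathbf T(\C)$. Its kernel is the maximal compact subgroup. Composing with $u$ gives the \emph{height} $L\to X_*(\mathbf T)\otimes\R$, which commutes with all morphisms of $1$-motives.

Let $\mathcal C$ be the abelian category of $1$-motives over $k$ up to isogeny, equipped with an action of $K_0$. For $\mathbf M\in\mathcal C$, the module $V(\mathbf M)$ is a $K$-vector space. The component of the height at the embedding $K_0\subset\C$ is a linear map
\[
\delta_{\mathbf M}:\Gr_0V(\mathbf M)\otimes_K\C\to W_{-2}V(\mathbf M)\otimes_K\C .
\]

\begin{corollary}\label{natural}
For $\mathbf M_1,\mathbf M_2\in\mathcal C$, every $K[G_k]$-linear map $V(\mathbf M_1)\to V(\mathbf M_2)$ commutes with $\delta$.
\end{corollary}

\begin{proof}
By Lemma \ref{tate}, it is a $\Q_\ell$-linear combination of morphisms of $\mathcal C$.
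\end{proof}

\subsection{The modules attached to a character}\label{s22}

Let $1\neq\psi\in\T[\ell^n]$. Put $H_K:=H\otimes K$, and let $\Lambda:=K\oplus H_K$ be the $K$-algebra in which $H_K$ is an ideal of square zero. Write $[\gamma]\in H_K$ for the class of $\gamma\in\Delta$, and define
\[
\tilde\psi:\Delta\to\Lambda^\times,\qquad\gamma\mapsto\psi(\gamma)(1+[\gamma]).
\]
Let $d:\Delta\to A_\psi$ be the universal continuous map to a finite $\Lambda$-module satisfying $d(\gamma\gamma')=d\gamma+\tilde\psi(\gamma)d\gamma'$. The differentials of a basis of the free pro-$\ell$ group $\Delta$ form a $\Lambda$-basis of $A_\psi$.

The linear map $\partial:A_\psi\to\Lambda$, $d\gamma\mapsto\tilde\psi(\gamma)-1$, is surjective because $\psi\neq1$. So $B_\psi:=\Ker\partial$ is free. Put
\[
\widetilde M_\psi:=A_\psi/H_KA_\psi,\qquad M_\psi:=B_\psi/H_KB_\psi .
\]
We have exact sequences
\[
0\to M_\psi\to\widetilde M_\psi\to K\to0,\qquad 0\to H_K\otimes M_\psi\to B_\psi\to M_\psi\to0 .
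\]

\begin{lemma}\label{functorial}
These modules depend functorially on the pair $(Q_n(U),\psi)$. The automorphism $\Int(h)$ acts on $B_\psi$ as multiplication by $\tilde\psi(h)$.
\end{lemma}

\begin{proof}
The map $(d,\tilde\psi)$ is a homomorphism from $\Delta$ to the metabelian group $A_\psi\rtimes\Lambda^\times$. It sends $\Delta_{(n)}$ into $A_\psi\rtimes(1+H_K)$, which is nilpotent of class at most $2$. So it factors through $Q_n(U)$. The last assertion follows from $d(h\gamma h^{-1})=\tilde\psi(h)d\gamma-(\partial d\gamma)\,dh$.
\end{proof}

Assume now that the cusps are $k$-rational and that $G_k$ acts trivially on $H/\ell^n$. Choose a cusp $x$, a local parameter $z_x\in k(X)$ at $x$, and the corresponding tangential base point \cite[\S15]{De2}. Then $G_k$ acts on $\Delta$ and on the modules above, semilinearly over $\Lambda$. We take for $\sigma_x$ the standard loop at this base point, so that $\tau(\sigma_x)=\sigma_x^{\chi(\tau)}$ for $\tau\in G_k$.

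Let $U_\psi\subset X_\psi$ be the covering attached to $\psi$, with the $k$-structure for which the lifts of the base point are rational. Let $\Gamma$ be its group. Sending $d\gamma$ to the lift of the loop $\gamma$ identifies
\begin{equation}\label{crowell}
M_\psi=H_1(U_\psi,\Q_\ell)\otimes_{\Q_\ell[\Gamma]}K,\qquad
\widetilde M_\psi=H_1(U_\psi,\text{lifts of the base point};\Q_\ell)\otimes_{\Q_\ell[\Gamma]}K .
\end{equation}
The weight $-2$ part of $H_1(U_\psi,\Q_\ell)$ is spanned by the loops around the cusps, subject to one $\Gamma$-invariant relation. Therefore
\begin{equation}\label{weight}
W_{-2}M_\psi\text{ has the basis }\{d\sigma_y\mid\psi(\sigma_y)=1\}.
\end{equation}
This is the largest subspace of $M_\psi$ on which an open subgroup of $G_k$ acts by $\chi$.

\begin{lemma}\label{motive}
Let $\psi\in\T_x^\circ[\ell^n]$, and let $w\in M_\psi$ be the class of $d\sigma_x$. Choose $e\in A_\psi$ with $\partial e=1$, and let $c(\tau)\in M_\psi$ be the class of $\tau e-e$.
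\begin{enumerate}[(1)]
\item We have $\widetilde M_\psi=V(\mathbf M_\psi)$ for some $\mathbf M_\psi\in\mathcal C$, with lattice $K_0e$ and cocharacter space $K_0w$. Moreover $\delta(e)=\pm R_x(\psi)w$, with a universal sign.
\item The element $w$ has a lift $\tilde w\in B_\psi$ such that $\chi(\tau)^{-1}\tau\tilde w-\tilde w=-[\sigma_x]\otimes c(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathbf J$ be the generalized Jacobian of $U_\psi$. It classifies line bundles of degree zero on $X_\psi$ trivialized at the cusps. To a divisor $D=\sum m_\gamma\,\gamma\tilde x$ of degree zero, attach $\mathcal O(D)$, trivialized by $z_x^{-m_\gamma}$ at $\gamma\tilde x$ and by $1$ at the other cusps. This defines a $1$-motive $[\Z[\Gamma]^0\to\mathbf J]$.

Its Tate module is the relative homology in \eqref{crowell}. Indeed, the tangential base point is the point $z_x=t$ over $k((t))$, with $G_k$ acting on the coefficients of Puiseux series. The divisor $D$, moved to the lifts of this point, gives an element of $\mathbf J(k((t)))$. It differs from the constant point above by an element of the torus whose coordinates are powers of $t$, and by an element of the formal group. Both have compatible $G_k$-invariant systems of $\ell$-power roots, so the Kummer classes agree. We put $\mathbf M_\psi:=[\Z[\Gamma]^0\to\mathbf J]\otimes_{\Q[\Gamma]}K_0$.

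Let $\mathcal G_D$ be a harmonic function on $U_\psi$, regular at the cusps outside $D$, with singularity $-m_\gamma\log|z_x|$ at $\gamma\tilde x$. Then $\|1\|=\exp(-\mathcal G_D)$ is a flat metric on $\mathcal O(D)$. The height of a point of $\mathbf J$ is given by the logarithms of the norms of its trivializations in a flat metric. So the height of $D$ is $\pm\sum_p\mathcal G_D^{\rm reg}(p)\,\sigma_p$, where $p$ runs over the cusps of $U_\psi$ and $\mathcal G_D^{\rm reg}(p)$ is the constant term.

In $\mathbf M_\psi$, the loop $\sigma_{\gamma\tilde x}$ becomes $\psi(\gamma)w$, and the other $\sigma_p$ vanish. The element $e$ is represented by $|\Gamma|^{-1}\sum\overline\psi(\gamma)\,\gamma\tilde x$, whose potential is $|\Gamma|^{-1}\mathcal G_{\overline\psi}$. Hence $\delta(e)=\pm R_x(\overline\psi)w=\pm R_x(\psi)w$.

(2) Write $\sigma=\sigma_x$. For $m\in\Z_\ell$ we have $d(\sigma^m)=(m+\binom m2[\sigma])d\sigma$. So $v:=(1-\frac12[\sigma])d\sigma$ satisfies $\tau v=\chi(\tau)v$ and $\partial v=[\sigma]$. Take $\tilde w:=v-[\sigma]e$.
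\end{proof}

\subsection{The comparison of Robin constants}\label{s23}

\begin{proposition}\label{compare}
Let $U_1,U_2$ be curves of type $(g,r)$ over $k$. Let $\alpha:Q_n(U_1)\to Q_n(U_2)$ be an equivariant isomorphism, inducing $\varphi:H_1\to H_2$.
\begin{enumerate}[(1)]
\item For $1\neq\psi\in\T_1[\ell^n]$, the map $\alpha$ carries $W_{-2}M_\psi$ onto $W_{-2}M_{\varphi_*\psi}$. In particular, $\psi$ and $\varphi_*\psi$ are unramified at the same number of cusps.
\item Let $x\in S_1$ and $x'\in S_2$. Let $\psi,\psi'\in\T_x^\circ[\ell^n]$ satisfy $\varphi_*\psi,\varphi_*\psi'\in\T_{x'}^\circ$. Then
\[
R_x(\psi,\psi')\,\varphi(\sigma_x)=R_{x'}(\varphi_*\psi,\varphi_*\psi')\,\sigma_{x'}\qquad\text{in }H_2\otimes\C .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may enlarge $k$ by a finite extension. Use tangential base points as above, at $x$ and $x'$ in case (2). Equivariance means that $\alpha\tau\alpha^{-1}=\Int(h(\tau))\,\tau$ on $Q_n(U_2)$. By continuity we may assume $h(\tau)\in(\Delta_2)_{(n)}$ for all $\tau\in G_k$. By Lemma \ref{functorial},
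\begin{equation}\label{twist}
\alpha(\tau v)=(1+[h(\tau)])\,\tau\alpha(v)\qquad(v\in B_\psi).
\end{equation}
So $\alpha:M_\psi\to M_{\varphi_*\psi}$ is $G_k$-equivariant, and (1) follows from \eqref{weight}.

For (2), let $w_i,\tilde w_i,c_i$ be the data of Lemma \ref{motive} for $\psi$ (if $i=1$) and $\varphi_*\psi$ (if $i=2$). Let $w_i',c_i'$ be those for $\psi'$ and $\varphi_*\psi'$. By (1), $\alpha(w_1)=\beta w_2$ and $\alpha(w_1')=\beta'w_2'$ with $\beta,\beta'\in K^\times$. Write $\alpha(\tilde w_1)=\beta(\tilde w_2+u)$ with $u\in H_{2,K}\otimes M_{\varphi_*\psi}$. Lemma \ref{motive}(2) and \eqref{twist} give
\begin{equation}\label{cocycle}
\varphi(\sigma_x)\otimes\beta^{-1}\alpha(c_1(\tau))=\sigma_{x'}\otimes c_2(\tau)-[h(\tau)]\otimes w_2-\bigl(\chi(\tau)^{-1}\tau u-u\bigr).
\end{equation}
There is a similar identity for $\psi'$, with the same $h(\tau)$.

Put
\[
N_1:=(M_\psi\oplus M_{\psi'})/K(w_1+w_1'),\qquad N_2:=(M_{\varphi_*\psi}\oplus M_{\varphi_*\psi'})/K(w_2+w_2').
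\]
The map $(\beta^{-1}\alpha,\beta'^{-1}\alpha)$ induces an isomorphism $\theta:N_1\to N_2$ of Galois modules with $\theta(w_1)=w_2$. When we add \eqref{cocycle} to its analogue, the terms involving $h$ cancel in $N_2$. Therefore
\begin{equation}\label{classes}
(\varphi\otimes\theta)\bigl(\sigma_x\otimes(c_1+c_1')\bigr)=\sigma_{x'}\otimes(c_2+c_2')\qquad\text{in }H^1(k,H_{2,K}\otimes N_2(-1)).
\end{equation}

We now realize both classes by $1$-motives, and describe the construction for $i=1$. In $\mathbf M_\psi\oplus\mathbf M_{\psi'}$, restrict the lattice to $K_0(e+e')$ and divide by the subtorus corresponding to $w_1+w_1'$. We obtain $\mathbf N_1\in\mathcal C$ such that $V(\mathbf N_1)$ is the extension of $K$ by $N_1$ with cocycle $c_1+c_1'$. By Lemma \ref{motive}(1), its height is $\pm R_x(\psi,\psi')w_1$.

Let $\mathbf H_1\in\mathcal C$ be the Cartier dual of the generalized Jacobian of $U_1$, tensored with $K_0$. Then $V(\mathbf H_1)=H_{1,K}^\vee(1)$, which has weights $0$ and $-1$. The cocharacter $\sigma_x$ defines a morphism $\mathbf H_1\to[K_0\to0]$. Put
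\[
\mathbf E_1:=\mathbf N_1\times_{[K_0\to0]}\mathbf H_1 .
\]
Then $V(\mathbf E_1)$ is the extension of $H_{1,K}^\vee(1)$ by $N_1$ with class $\sigma_x\otimes(c_1+c_1')$. The projection $\mathbf E_1\to\mathbf N_1$ is an isomorphism on $W_{-2}$. So, viewing $\delta_{\mathbf E_1}$ as an element of $W_{-2}H_1\otimes W_{-2}N_1\otimes\C$, we have
\[
\delta_{\mathbf E_1}=\pm R_x(\psi,\psi')\,\sigma_x\otimes w_1,\qquad\text{and likewise}\qquad
\delta_{\mathbf E_2}=\pm R_{x'}(\varphi_*\psi,\varphi_*\psi')\,\sigma_{x'}\otimes w_2,
\]
with the same sign.

By \eqref{classes}, there is a Galois isomorphism $V(\mathbf E_1)\to V(\mathbf E_2)$ inducing $\theta$ on the submodule and the contragredient of $\varphi$ on the quotient. Corollary \ref{natural} gives $(\varphi\otimes\theta)\delta_{\mathbf E_1}=\delta_{\mathbf E_2}$, which is the assertion.
\end{proof}

\section{The variation of Robin constants in families}\label{s3}

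We show that the Robin constants are tame functions of the curve, and deduce a compactness principle for them.

\medskip\noindent{\bf Notation of section \ref{s3}.} We assume $g\geq1$ and $r\geq3$. ``Definable'' refers to the structure $\R_{\rm an,exp}$. Let $\mathcal M$ be the complex moduli scheme of curves of genus $g$ with $r$ ordered points and a level $3$ structure. We cover $\mathcal M(\C)$ by finitely many contractible semialgebraic open sets, called \emph{charts}. Over each chart we fix a topological trivialization of the universal punctured curve. This identifies the fundamental groups, cusps and characters of all its fibres.

\medskip
We use two results from o-minimal geometry.
\begin{itemize}
\item The structure $\R_{\rm an,exp}$ is o-minimal, and every definable set is a finite union of connected definable analytic cells \cite{DM}.
\item For an algebraic flat bundle with regular singularities and quasi-unipotent monodromy at infinity, the flat coordinates of algebraic sections are definable on simply connected definable open sets \cite[Theorem 1.2]{BM}.
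\end{itemize}

\begin{lemma}\label{definable}
For $\psi,\psi'\in\T_x^\circ$ of finite order, $R_x(\psi,\psi')$ is a definable real-analytic function on each chart.
\end{lemma}

\begin{proof}
Let $X'\to X$ be the covering with group $H_\Z/(\Ker\psi\cap\Ker\psi')$. On $X'$, the function $\operatorname{Re}(\mathcal G_\psi-\mathcal G_{\psi'})$ is a potential of the real divisor
\[
D=\sum_\gamma\operatorname{Re}\bigl(\psi(\gamma)-\psi'(\gamma)\bigr)\,\gamma\tilde x .
\]
It is harmonic at $\tilde x$, with value $R_x(\psi,\psi')$. It vanishes at any point $\tilde y$ above a cusp $y\neq x$, because $\sigma_y$ fixes $\tilde y$ and $\psi(\sigma_y),\psi'(\sigma_y)\neq1$. Hence
\[
R_x(\psi,\psi')=-\operatorname{Re}\int_{\tilde y}^{\tilde x}\omega_D,
\]
where $\omega_D$ is the differential of the third kind with residue divisor $D$ and purely imaginary periods.

The curves $X'$, with their cusps, form an algebraic family over a finite \'etale covering of $\mathcal M$. The Gauss--Manin connection on $H^1(X'-|D|,\{\tilde x,\tilde y\})$ is regular, with quasi-unipotent monodromy at infinity. So, Zariski locally, the integrals of an algebraic basis of logarithmic forms over flat relative cycles are definable holomorphic functions. The form $\omega_D$ is the unique solution of a real linear system whose coefficients are the real and imaginary parts of these integrals. The lemma follows.
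\end{proof}

Fix a non-principal ultrafilter on an infinite set of positive integers. ``Almost all $n$'' refers to this ultrafilter.

\begin{lemma}\label{generic}
Let $Z$ be a definable real-analytic manifold and $\mathcal F$ a countable set of definable analytic functions on $Z$. Let $Y\subset Z$ be definable, and let $z_n\in Y$ for almost all $n$. Then there is $z\in Y$ such that, for every $F\in\mathcal F$,
\[
F(z)=0\iff F(z_n)=0\text{ for almost all }n .
\]
\end{lemma}

\begin{proof}
Choose a definable subset $C\subset Y$ of least dimension containing almost all $z_n$. We may assume that $C$ is a connected analytic cell. If $F$ does not vanish identically on $C$, its zero set in $C$ is closed and nowhere dense, hence of smaller dimension. By minimality, $F(z_n)\neq0$ for almost all $n$. By Baire's theorem, some $z\in C$ lies outside all these zero sets.
\end{proof}

\section{The bi-anabelian results}\label{s4}

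Subsection \ref{s41} proves Theorem \ref{main} when $g\geq1$ and $r\geq3$. Subsection \ref{s42} deduces the other cases and the corollaries.

\medskip\noindent{\bf Notation of section \ref{s4}.} We fix $b\geq2$. An isomorphism of curves \emph{realizes} $\alpha$ if it induces the same map $H_1/\ell^b\to H_2/\ell^b$.

\begin{lemma}\label{rigid}
Let $U_1,U_2$ be affine hyperbolic curves over $k\subset\C$, and let $\alpha:Q_n(U_1)\to Q_n(U_2)$ be equivariant. At most one isomorphism $U_{1,\C}\to U_{2,\C}$ realizes $\alpha$. If one exists, it is defined over $k$.
\end{lemma}

\begin{proof}
Let $f$ be an automorphism of $U=U_{1,\C}$ acting trivially on $H/\ell^b$. It has finite order $m$, so it acts trivially on $H_\Z$ by Minkowski's lemma. Then $U$ and $U/\langle f\rangle$ have the same Euler characteristic $e<0$. The Riemann--Hurwitz formula gives $e\leq me$, so $m=1$. This proves uniqueness.

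The scheme of isomorphisms is finite, so an isomorphism realizing $\alpha$ is defined over $\overline k$. Its Galois conjugates also realize $\alpha$, so it descends to $k$.
\end{proof}

\subsection{The case $g\geq1$ and $r\geq3$}\label{s41}

\begin{theorem}\label{mainA}
Theorem \ref{main} holds if $g\geq1$ and $r\geq3$.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{rigid}, for infinitely many $n$ there are a finitely generated field $k_n\subset\C$, curves $U_{1,n},U_{2,n}$ over $k_n$, and an equivariant isomorphism $\alpha_n:Q_n(U_{1,n})\to Q_n(U_{2,n})$ which is not realized over $\C$. Choose points $z_n\in\mathcal M(\C)^2$ representing these pairs, and a non-principal ultrafilter on the set of such $n$. Almost all $z_n$ lie in one product $Z$ of two charts. The trivializations identify the geometric pro-$\ell$ fundamental groups with two fixed free pro-$\ell$ groups $\Delta_1,\Delta_2$.

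Lift $\alpha_n$ to a homomorphism $\Delta_1\to\Delta_2$, still denoted $\alpha_n$. It is surjective by the Frattini argument, hence bijective. The space of such isomorphisms is compact, so the $\alpha_n$ have a limit $\alpha$ along the ultrafilter. Let $\varphi_n,\varphi:H_1\to H_2$ be the induced maps. For each $\psi\in\T_1[\ell^\infty]$ we have $\varphi_{n*}\psi=\varphi_*\psi$ for almost all $n$.

\smallskip
\emph{(Step 1) The cusps.} By Proposition \ref{compare}(1), $\varphi_*$ maps $\bigcup_{x\in S_1}\T_x[\ell^\infty]$ onto $\bigcup_{y\in S_2}\T_y[\ell^\infty]$. A divisible group is not a finite union of proper subgroups. So there is a bijection $x\mapsto x'$ with $\varphi_*\T_x[\ell^\infty]=\T_{x'}[\ell^\infty]$. Thus $\varphi(\sigma_x)$ is a unit multiple of $\sigma_{x'}$. The relation $\sum\sigma_x=0$ shows that the unit $\mu\in\Z_\ell^\times$ is the same for all $x$.

\smallskip
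\emph{(Step 2) The intersection form.} Let $\psi\in\T_x^\circ[\ell^\infty]$. By Proposition \ref{compare}(1) and \eqref{weight}, $d(\alpha_n\sigma_x)$ is a multiple of $d\sigma_{x'}$ in $\widetilde M_{\varphi_*\psi}$ for almost all $n$. By continuity, the same holds for $d(\alpha\sigma_x)$.

Let $\overline\Delta$ be the quotient of $\Delta_2$ by the normal closure of $\sigma_{x'}$. It is a free pro-$\ell$ group. Let $\gamma\in\overline\Delta$ be the image of $\alpha\sigma_x$. We have just seen that the Fox derivatives of $\gamma$, taken in $\Z_\ell[[\overline\Delta^{\rm ab}]]$, vanish at every character in $\T_{x'}^\circ[\ell^\infty]$. After multiplication by $\prod_{y\neq x'}(\sigma_y-1)$ they vanish at all characters of finite order. The ring is a domain and this product is non-zero, so the Fox derivatives are zero. Their constant and linear terms give the class of $\gamma$ modulo $C^3(\overline\Delta)$. Hence $\gamma\in C^3(\overline\Delta)$.

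Let $\Delta_i^c$ be the quotient of $\Delta_i/C^3(\Delta_i)$ obtained by making all $\sigma_y$ central. By Step 1, $\alpha$ induces an isomorphism $\Delta_1^c\to\Delta_2^c$. By the preceding paragraph it sends $\sigma_x$ to a power of $\sigma_{x'}$, and the exponent is $\mu$. The commutator subgroup of $\Delta_i^c$ is $\bigwedge^2H_1(X_i,\Z_\ell)$. By the surface relation, $\prod_y\sigma_y$ is the bivector dual to the intersection form, up to a universal sign. So $\varphi$ multiplies the intersection form by $\mu$. This is condition (i) of Proposition \ref{torelli}.

\smallskip
\emph{(Step 3) A generic pair of curves.} Let $Y\subset Z$ be the set of pairs of curves between which no isomorphism induces $\varphi$ modulo $\ell^b$. Its complement is the image of a union of connected components of the finite scheme of isomorphisms, restricted to $Z$. So $Y$ is semialgebraic. It contains almost all $z_n$.

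Let $\mathcal F$ be the ring generated by the functions
\[
\kappa_1^x(\psi,\psi'):=R_x(\psi,\psi'),\qquad\kappa_2^x(\psi,\psi'):=R_{x'}(\varphi_*\psi,\varphi_*\psi')
\]
on $Z$, for $x\in S_1$ and $\psi,\psi'\in\T_x^\circ[\ell^\infty]$. It is countable. By Lemmas \ref{definable} and \ref{generic}, there is $z\in Y$ at which exactly those elements of $\mathcal F$ vanish that vanish at almost all $z_n$.

Fix $x$ and drop it from the notation. For each pair $p=(\psi,\psi')$, Proposition \ref{compare}(2) gives
\begin{equation}\label{final}
\kappa_1(p)(z_n)\,\varphi_n(\sigma_x)=\kappa_2(p)(z_n)\,\sigma_{x'}\qquad\text{for almost all }n .
\end{equation}
By Lemma \ref{asym}, there is a pair $p_0$ with $\kappa_1(p_0)(z)\neq0$. Both vectors $\varphi_n(\sigma_x)$ and $\sigma_{x'}$ are non-zero. So \eqref{final} shows that
\[
\kappa_2(p_0)\neq0\qquad\text{and}\qquad\kappa_1(p_0)\kappa_2(p)=\kappa_2(p_0)\kappa_1(p)
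\]
at almost all $z_n$, and hence at $z$. Thus the pair of curves $z$ satisfies condition (ii) of Proposition \ref{torelli}, with $t_x=\kappa_2(p_0)(z)/\kappa_1(p_0)(z)$.

\smallskip
\emph{(Step 4) The contradiction.} Proposition \ref{torelli} gives $t_x=1$. So $\kappa_1(p_0)=\kappa_2(p_0)\neq0$ at $z$, and hence at almost all $z_n$. By \eqref{final}, $\varphi_n(\sigma_x)=\sigma_{x'}$ for almost all $n$. Therefore $\mu=1$. Proposition \ref{torelli} now shows that $\varphi$ is induced by an isomorphism between the two curves of the pair $z$. This contradicts $z\in Y$.
\end{proof}

\subsection{The general case}\label{s42}

\begin{theorem}\label{mainB}
Theorem \ref{main} holds if $g=0$ or $r\leq2$.
\end{theorem}

\begin{proof}
Embed $k$ in $\C$. Let $U_i^\flat\to U_{i,\overline k}$ be the covering corresponding to $\Delta_i^\flat=(\Delta_i)_{(2)}$. Its type $(g^\flat,r^\flat)$ depends only on $(g,r,\ell)$. If $g=0$, it dominates the Fermat curve of degree $\ell^2$. If $g\geq1$, every cusp has at least $\ell^{4g}$ preimages. In both cases $g^\flat\geq1$ and $r^\flat\geq3$. Put $n_0:=n_0(g^\flat,r^\flat,\ell,b)$, and let $n\geq n_0$.

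The image of $\Delta_i^\flat$ in $Q_n(U_i)$ is the characteristic open subgroup $Q_n(U_i^\flat)$. So $\alpha$ restricts to an isomorphism $\alpha^\flat$ of these subgroups. Over a finite extension of $k$, rational base points give models of $U_i^\flat$ and Galois actions on $Q_n(U_i)$, with $\alpha\tau\alpha^{-1}=\Int(h(\tau))\tau$. After a further finite extension we may take $h(\tau)\in\Delta_2^\flat$. Then $\alpha^\flat$ is equivariant. By Theorem \ref{mainA}, a unique $\overline k$-isomorphism $f^\flat:U_1^\flat\to U_2^\flat$ realizes it.

The arithmetic fundamental group $\Pi_i$ of $U_i$ acts on the scheme $U_i^\flat$, with quotient $U_i$. Let $\pi_1\in\Pi_1$. By equivariance, there is $\pi_2\in\Pi_2$ with the same image in $G_k$ such that $\alpha\Int(\pi_1)\alpha^{-1}=\Int(\pi_2)$ on $Q_n(U_2)$. Then $\pi_2f^\flat\pi_1^{-1}$ is a $\overline k$-isomorphism realizing $\alpha^\flat$, so it equals $f^\flat$. The same holds with the indices exchanged. Hence $f^\flat$ descends to a $k$-isomorphism $f:U_1\to U_2$.

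The image of $(\Delta_i^\flat)^{\rm ab}$ in $H_i$ is $\ell^2H_i$. So $f$ and $\alpha$ agree on $\ell^2H_1/\ell^{b+2}H_1$, and therefore on $H_1/\ell^b$. Uniqueness is Lemma \ref{rigid}.
\end{proof}

\begin{corollary}\label{cor}
Let $r\geq1$ and $2g-2+r>0$, and let $k$ be finitely generated over $\Q$.
\begin{enumerate}[(1)]
\item Let $n=n_0(g,r,\ell,2)$, and let $Q$ be the abstract group $Q_n(U)$ for curves of type $(g,r)$. Then $\Out(Q)$ is a compact $\ell$-adic Lie group. Two curves of type $(g,r)$ over $k$ are isomorphic if and only if their representations $G_k\to\Out(Q)$ are conjugate.
\item Let $m=2$ if $g\geq1$ and $r\geq3$, and $m=3$ otherwise. For every equivariant isomorphism between the maximal $m$-step solvable quotients of $\Delta_1$ and $\Delta_2$, a unique $k$-isomorphism $U_1\to U_2$ induces the same map $H_1\to H_2$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The automorphism group of a compact $\ell$-adic Lie group is again such a group \cite[Theorem 5.7 and Chapter 8]{DDMS}. The rest is Theorem \ref{main}.

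(2) The given map induces equivariant isomorphisms $Q_n(U_1)\to Q_n(U_2)$ for all $n$. Apply Theorem \ref{main} for each $b$. By uniqueness for $b=2$, the resulting isomorphism of curves does not depend on $b$.
\end{proof}

\end{document}
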